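\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{assumption}[teo]{Assumption}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathbb I}
\newcommand{\bG}{\mathbf G}
\newcommand{\bS}{\mathbf S}
\newcommand{\fr}{\mathfrak}
\newcommand{\cl}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Greenberg's conjecture for Hilbert modular Hida families]{Torus periods, Heegner points and Greenberg's conjecture for Hilbert modular Hida families}
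\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field and $p\geq5$ a prime with a place $v$ such that $F_v=\Q_p$. We consider self-dual Hida families of Hilbert modular forms over $F$ which are Steinberg at some finite place. We prove that, when only the character at $v$ varies, all but finitely many members of parallel weight two have analytic rank at most one, as predicted by Greenberg. It follows that the big Selmer group has rank $0$ or $1$ according to the root number and that, for root number $+1$, the central value is generically non-zero in all weights. We also show that only $O(p^{n/2})$ such forms of parallel weight two and conductor $\fr Nv^n$, ordinary or not, have analytic rank greater than one. No condition is imposed on residual representations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Greenberg predicted in \cite{Gr2} that, along a self-dual Hida family, the central order of vanishing of the $L$-function is generically $0$ or $1$. This is the unproved input of the theory of big Heegner points. The results on ranks of Selmer groups obtained by Howard (\cite{Ho1}), and by Longo and Vigni in their joint treatment of definite and indefinite quaternion algebras (\cite{LV}), are conditional on non-vanishing statements of this kind; see \cite{Fo} and \cite{Di} for the theory over totally real fields. In this article we prove the prediction over an arbitrary totally real field under two local hypotheses, the statement on derivatives being restricted to weight two.

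Fix a totally real field $F$ of degree $d$, a prime $p\geq5$, a place $v\mid p$ and a finite place $u\neq v$.

\begin{assumption}
We have $F_v=\Q_p$. By a \emph{form} we always mean a cuspidal automorphic representation $\pi$ of $\PGL_2(\A_F)$, in the discrete series at every real place, such that $\pi_u$ is an unramified twist of the Steinberg representation.
\end{assumption}

The second condition says that $u$ divides the conductor exactly once. It excludes complex multiplication. Write $\eps(\pi)$ for the root number of $\pi$, $r(\pi)$ for the order of $L(\pi,s)$ at the centre $s=\half$, $\Q(\pi)$ for the Hecke field, and $\rho_\pi$ for the Galois representation, normalized to have cyclotomic determinant.

\subsection{Hida families}

Suppose that $u\nmid p$. Let $\cl R$ be a branch of Hida's nearly ordinary Hecke algebra with trivial central character (\cite{Hi1}) whose classical points $x$ give forms $\pi_x$ in the above sense. The scheme $\cl X:=\Spec\cl R[1/p]$ has dimension $d$. Let $\eps$ be its generic root number and $\mathbf V$ its self-dual Galois representation.

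\begin{teo}\label{A}
\begin{enumerate}
\item On every curve in $\cl X$ along which only the weight and the character at $v$ vary, the other weights being $2$, all but finitely many points of parallel weight two satisfy $r(\pi_x)\leq1$. Such points are Zariski dense in $\cl X$.
\item Nekov\'a\v r's Selmer group $\wt H^1_f(F,\mathbf V)$ has generic rank $(1-\eps)/2$, and $\dim H^1_f(F,\rho_{\pi_x})=(1-\eps)/2$ for all classical $x$ in a dense open subset of $\cl X$.
\item If $\eps=1$ then $L(\pi_x,\half)\neq0$ for all classical $x$, of any weight, in a dense open subset of $\cl X$.
\end{enumerate}
\end{teo}

This is proved in Section \ref{sec-appl}. For $F=\Q$ a dense open subset omits only finitely many points. In the setting of \cite{LV} with $N^-\neq1$ one may take $u\mid N^-$, and apply the theorem to the family and to its twist by the imaginary quadratic field $K$. The Selmer group over $K$ therefore has rank $0$ or $2$ in the definite case, according as $\eps=1$ or $-1$, and rank $1$ in the indefinite case. These are the ranks predicted in \cite[\S9.2, \S10.2]{LV}.

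The conjecture has been established for families with complex multiplication in \cite{Gr1}, \cite{Ro}, \cite{Ji} and \cite{BuD}. Without complex multiplication, the available results start from one well-behaved member and propagate its behaviour through the family (\cite{Ho2}, \cite{Di}, \cite{Vi}). Theorem \ref{A} requires no such member.

\subsection{Towers and Hecke fields}

As in Rohrlich's work \cite{Ro}, we use that the condition $r(\pi)\geq2$ is invariant under Galois conjugation in weight two. The conjugates of an ordinary form need not be ordinary, so we study all forms of given tame level. Fix an ideal $\fr N$ prime to $v$ and exactly divisible by $u$.

\begin{teo}\label{B}
The number of forms of parallel weight two and conductor $\fr Nv^n$ with $r(\pi)\geq2$ is $O(p^{n/2})$.
\end{teo}

The total number of such forms has order $p^n$. By \cite{Zh}, the abelian varieties attached to all the others satisfy the rank part of the Birch and Swinnerton-Dyer conjecture and have finite Shafarevich--Tate group. A member of a Hida family of conductor $\fr Nv^n$ has $\gg p^{n/2}$ conjugates for cyclotomic reasons, so Theorem \ref{B} just fails to imply Theorem \ref{A}. The missing factor is supplied by the next result.

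\begin{teo}\label{C}
On each curve as in Theorem \ref{A}, the degree of $\Q(\pi_x)(\mu_{p^\infty})$ over $\Q(\mu_{p^\infty})$ tends to infinity as $x$ runs over the points of parallel weight two.
\end{teo}

Statements of this type are due to Hida (\cite{Hi2}). His argument, as presented in \cite[\S6.1]{St}, uses that Weil $\ell$-numbers of fixed weight and bounded degree over $\Q(\mu_{p^\infty})$ form finitely many classes modulo roots of unity. The roots of $X^2-(\zeta+\zeta^{-1})X+\ell$, for $\zeta\in\mu_{p^\infty}$, show that this cannot be used as it stands. We therefore give an independent proof in Section \ref{sec-fields}. Its first step follows ideas of Hida and Stubley.

\subsection{The definite case}

For root number $+1$ we first let one weight grow.

\begin{teo}\label{D}
The number of forms of conductor $\fr N$ and weight $(k,2,\dots,2)$ with $\eps(\pi)=1$ and $L(\pi,\half)=0$ is bounded independently of $k$.
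\end{teo}

Analytic methods give a positive proportion of non-vanishing (\cite{IS}, \cite{WYZ}). For $F=\Q$ and level one, Xue recently obtained the bound $O(\sqrt k)$ (\cite{Xu}).

Our proof uses the $p$-adic local Langlands correspondence to show that the vanishing of a torus period is a Zariski closed condition on the completed Hecke algebra, once the sign of the normalizer of the torus is fixed. This sign plays a role like that of the local sign decomposition of \cite{BKNO}. Proper closed subsets contain few classical points, by the Iwasawa-theoretic method of Calegari--Emerton, Marshall and Fu (\cite{CE}, \cite{Ma}, \cite{Fu}). To exclude vanishing on a whole component, we deform at many auxiliary primes. This propagates the vanishing to a positive proportion of quadratic twists, which a large sieve inequality forbids.

\subsection{The indefinite case}

For derivatives we restrict the $p$-adic abelian integral of a weight two form to the orbit of a CM point in Drinfeld's tower. The result is a torus-invariant vector in the completed cohomology of the \emph{definite} algebra, and its torus periods are logarithms of Heegner points. This construction is inspired by \cite{BD}, \cite{LZZ} and \cite{Hw}. It transfers the non-vanishing of the definite case to forms which are supercuspidal at $v$. A Heegner class over the whole completed Hecke algebra then carries it to principal series.

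Some parts of Greenberg's conjecture are not reached. We do not treat complex derivatives in weight greater than two, derivatives of $p$-adic $L$-functions, primes $p$ with no place of degree one, or families with no Steinberg place.

\section{Iwasawa modules and Banach representations}

Let $\ell\geq5$ be a prime and $E/\Q_\ell$ a sufficiently large finite extension, with ring of integers $\cl O$, uniformizer $\varpi$ and residue field $\mathbb F$. Put $G:=\PGL_2(\Q_\ell)$ and $G_0:=\PGL_2(\Z_\ell)$, and let $G_m$ be the principal congruence subgroup of level $\ell^m$. For even $k\geq2$ set $W_k:=\mathrm{Sym}^{k-2}\otimes\det^{1-k/2}$. The letter $\tau$ denotes an irreducible smooth $\bar\Q_\ell$-representation of $G_0$.

\subsection{Growth of multiplicities}

A function $\mu(\tau,k)$ is said to have \emph{density} $\delta$ if
\begin{equation}\label{density}
\mu(\tau,k)=\delta(k-1)\dim\tau+O_\tau(1),\qquad
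\sum_{\tau|_{G_m}=1}\dim\tau\cdot\bigl|\mu(\tau,2)-\delta\dim\tau\bigr|=O(\ell^{2m}).
\end{equation}

\begin{lemma}\label{growth}
Let $H$ be an admissible Banach representation of $G_0$, and let $\varrho$ be the rank of its dual over $\cl O[\![G_1]\!][1/\ell]$. Then $\dim\Hom_{G_0}(\tau\otimes W_k,H\otimes\bar\Q_\ell)$ has density $\varrho/[G_0:G_1]$.
\end{lemma}

\begin{proof}
The dual $X$ is finitely generated over $\Lambda:=\cl O[\![G_0]\!][1/\ell]$. The multiplicity is the dimension of $(X\otimes\tau\otimes W_k)_{G_0}$, a right exact functor of $X$.

Suppose that $X$ is torsion. By \cite[Theorem 1.4]{Fu}, the dimension of $(X'\otimes W_k)_{G_1}$ is bounded in $k$ for any torsion module $X'$, in particular for $X\otimes\tau$. By \cite{Ha}, $\dim X_{G_m}=O(\ell^{2m})$. These are the two estimates with $\delta=0$.

In general, $G_0$ has no non-trivial finite normal subgroup, so $\mathbb F[\![G_0]\!]$, and hence $\Lambda$, is prime (\cite[Theorem A]{AB}). Its quotient ring is thus simple artinian. Hence there are $a\geq1$, $b\geq0$ and maps $X^a\to\Lambda^b$, $\Lambda^b\to X^a$ with torsion cokernels. Necessarily $b/a=\varrho/[G_0:G_1]$, and the lemma follows from the torsion case.
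\end{proof}

\subsection{The local correspondence}

Let $H$ be an admissible unitary Banach representation of $G$ and $M$ the dual of its unit ball. We use the following results.
\begin{itemize}
\item[(P1)] A finite product $Z$ of universal deformation rings of two-dimensional pseudocharacters of $\mathrm{Gal}(\bar\Q_\ell/\Q_\ell)$, with cyclotomic determinant, acts functorially on $M$. The $Z$-module $\End_G(M)$ is finite, and $M/\mathrm{rad}(Z)M$ has finite length (\cite[Theorem 1.5, the text following it, and Proposition 1.8]{Pa2}).
\item[(P2)] If $H$ is killed by the maximal ideal of $Z[1/\ell]$ attached to an absolutely irreducible representation $V$, then $H$ is a finite sum of copies of an irreducible non-ordinary representation $\Pi(V)$ (\cite[Theorem 1.10]{Pa2}).
\item[(P3)] If $V$ is moreover crystalline with distinct Hodge--Tate weights, then $\Pi(V)$ is the universal unitary completion of the associated locally algebraic representation (\cite{BB}, \cite{Pa1}).
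\end{itemize}

\subsection{Torus invariants}

Let $T\subset G$ be a non-split torus. It is the product of $\Z_\ell$ and a finite group of order prime to $\ell$, and it acts simply transitively on $\mathbb P^1(\Q_\ell)$. In particular, a principal series over $\mathbb F$ has a one-dimensional space of $T$-invariants. Let $j$ be an element of the normalizer of $T$ not in $T$. Morra has described the restriction of modular representations to $T$ (\cite{Mor}); we include a proof of what we need.

\begin{lemma}\label{modl}
If $\bar\pi$ is an absolutely irreducible admissible $\mathbb F$-representation of $G$, then $\dim\bar\pi^T\leq2$.
\end{lemma}

\begin{proof}
By \cite{BL}, $\bar\pi$ is a quotient of $\text{c-Ind}_{G_0}^G\bar W/(\mathsf T-\lambda)$ for a Serre weight $\bar W$. Let $R_n$ be the space of sections supported on the $n$-th shell of vertices around the vertex or edge of the tree preserved by $T$. The torus is transitive on each shell. So, for $n\geq1$, the stabilizer of a vertex in the $n$-th shell is transitive on its $\ell$ outer neighbours, and contains an element acting on the fibre $\bar W$ through a non-trivial unipotent of $\PGL_2(\mathbb F_\ell)$. As $\bar W$ is cyclic under such an element, $R_n$ is a cyclic $\mathbb F[\![T]\!]$-module.

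The component $R_n\to R_{n-1}$ of $\mathsf T$ is surjective, because $\ell$ of the $\ell+1$ highest weight lines span $\bar W$. Thus the images of $R_n\oplus R_{n+1}$ in $\bar\pi$ increase and exhaust it. Each is a finite module with two generators over $\mathbb F[\![T]\!]$, which is a product of discrete valuation rings. Its invariants therefore have dimension at most $2$.
\end{proof}

\begin{prop}\label{two}
If $V$ is absolutely irreducible, then $\dim\Pi(V)^T\leq2$.
\end{prop}

\begin{proof}
It suffices to find an invariant lattice $\Theta$ with $\dim(\Theta/\varpi)^T\leq2$. By \cite[Theorem 1.1]{Pa2} there are three cases. The reduction is supersingular, or it is an extension of two irreducible principal series, or up to twist its constituents are $\mathbf 1$, the Steinberg representation $\mathrm{Sp}$ and a principal series $\pi_\alpha$, each occurring once. The first two cases are settled above.

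In the third case, take for the dual of $\Theta$ the image of a non-zero map from the projective envelope of $\mathbf 1$. Then $\Theta/\varpi$ has socle $\mathbf 1$. We have $\Ext^1_G(\mathrm{Sp},\pi_\alpha)=0$ and $\dim\Ext^1_G(\mathrm{Sp},\mathbf 1)=1$ by \cite[\S10.1]{Pa2}. Hence $\Theta/\varpi$ contains the principal series induced from the trivial character, with quotient $\pi_\alpha$, and the bound follows.
\end{proof}

\section{Families of automorphic forms}

Fix a real place $\sigma$. Until \S\ref{sec-last}, every form has some weight $k(\pi)$ at $\sigma$ and weight $2$ at the other real places. Write $L(\pi,s)=\sum\lambda_\pi(\fr n)N\fr n^{-s}$, so that the Hecke operator $T(\fr q)$ has eigenvalue $a_{\fr q}(\pi)=N\fr q^{1/2}\lambda_\pi(\fr q)$.

Call a finite place $w\neq u$ \emph{good} if $F_w=\Q_\ell$ with $\ell\geq5$. For such $w$ we identify $\C$ with $\bar\Q_\ell$ in such a way that $\sigma$ induces $w$.

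\subsection{Tame data}

A \emph{tame datum} $\Delta$ consists of an ideal $\fr N$ exactly divisible by $u$, a sign for each prime dividing $\fr N$, and a product $\fr d$ of distinct good primes not dividing $\fr N$. Let $\cl A(\Delta)$ be the set of forms $\pi$ such that:
\begin{itemize}
\item at $\fr q\mid\fr N$, the conductor of $\pi_{\fr q}$ is the $\fr q$-part of $\fr N$ and the root number is the given sign;
\item at $\fr q\mid\fr d$, $\pi_{\fr q}$ is a ramified quadratic twist of an unramified representation;
\item $\pi$ is unramified at all other finite places.
\end{itemize}
For a good $w\nmid\fr{Nd}$, define $\cl A(\Delta,w)$ by dropping the condition at $w$. A subset $\cl S\subset\cl A(\Delta,w)$ has \emph{density} $\delta$ if the function
\[ \mu_{\cl S}(\tau,k):=\sum_{\pi\in\cl S,\ k(\pi)=k}\dim\Hom_{G_0}(\tau,\pi_w) \]
has density $\delta$. It is \emph{thin} if $\delta=0$. Subsets and finite unions of thin sets are thin.

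\subsection{Periods and Heegner points}\label{sec-periods}

Let $B_0$ and $B_1$ be the quaternion algebras over $F$ which are split at all finite places other than $u$, with $B_0$ totally definite and $B_1$ split at $\sigma$ and at no other real place. Put $\bG_i:=B_i^\times/F^\times$.

Fix $\Delta$, $w$ and a non-split torus $T\subset G$. A CM extension $K/F$ is \emph{adapted} to $(B_i,T)$ if $K_w$ is the splitting field of $T$ and all primes dividing $\fr{Nd}$ split in $K$, except that $u$ is inert when $B_i$ ramifies at $u$. We then embed $\bS:=K^\times/F^\times$ in $\bG_i$ and replace $T$ by its conjugate $\bS(F_w)$. Let $\omega_K$ be the quadratic character of $K$, so that $L(\pi_K,s)=L(\pi,s)L(\pi\otimes\omega_K,s)$.

Call $\pi\in\cl A(\Delta,w)$ \emph{$T$-distinguished} if $\pi_w^T\neq0$. Call a quadratic Hecke character $\eta$ \emph{allowed} if it is locally trivial at the real places and at the primes dividing $\fr{Nd}w$. In that case $\eps(\pi\otimes\eta)=\eps(\pi)$. We need the following facts.

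\begin{itemize}
\item[(W1)] (\cite{Tu}, \cite{Sa1}.) We have $\dim\pi_w^T\leq1$. Irreducible principal series are always distinguished. For unramified $T$, $\pi$ is distinguished exactly when its conductor exponent at $w$ is even. For ramified $T$, supercuspidal representations of even conductor exponent are not distinguished. If $\pi$ is not distinguished, then $\pi_w$ transfers to the division algebra and has a $T$-fixed vector there. If $\pi$ is distinguished, $\eta$ is allowed and $K$ is adapted to $(B_i,T)$, then $(\pi\otimes\eta)_K$ has root number $(-1)^i$.

\item[(W2)] (\cite[Theorem 4]{Pr}.) The element $j$ acts on $\pi_w^T$ by $\eps(\pi_w)$. It therefore acts on $(\pi_w\otimes W_k)^T$ by $s(\pi):=(-1)^{k/2-1}\eps(\pi_w)$, where $k=k(\pi)$. The product $s(\pi)\eps(\pi)$ depends only on $\Delta$.

\item[(W3)] (\cite{Wa}.) Let $\pi$ be distinguished, $\eta$ allowed and $K$ adapted to $(B_0,T)$. The period over $\bS$ against $\eta\circ N_{K/F}$ is a non-zero functional on the transfer of $\pi$ to $\bG_0$ if and only if $L((\pi\otimes\eta)_K,\half)\neq0$.

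\item[(W4)] (\cite{YZZ}.) Let a form $\pi$ of weight two occur in a tower of Shimura curves, with non-zero $\bS$-invariant local functionals at all finite places. Let $y$ be a point of the tower fixed by $\bS(F)$. The $\pi$-component of the class of some \emph{Heegner divisor} $\sum_{t}ytg$ is non-zero if and only if $L'(\pi_K,\half)\neq0$. Here $g$ is a finite adelic point and the sum is over an $\bS(\A_f)$-orbit at finite level.

\item[(W5)] (\cite[Theorem B]{FH}.) If the local conditions defining adapted fields force $\eps(\pi\otimes\eta\omega_K)=1$, then $L(\pi\otimes\eta\omega_K,\half)\neq0$ for some adapted $K$.
\end{itemize}

Away from $w$, the representation $\pi$ is generated by any non-zero vector. So a non-zero functional as in (W3) or (W4) is non-zero on a translate, by some $g$ trivial at $w$, of the vector which is torus-invariant at $w$ and at infinity and new elsewhere.

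To make divisors of degree zero on every component we apply $e:=T(\fr q_0)^2-(N\fr q_0+1)^2$, for an auxiliary unramified prime $\fr q_0$. It acts invertibly on every form.

\subsection{Completed cohomology}

Fix $i\in\{0,1\}$. Let $U\subset\bG_i(\A_f^w)$ be the image of the units of an Eichler order of reduced discriminant $\fr N$ whose determinant is a square at the primes dividing $\fr d$. Let $\wt H$ be the completed cohomology of $\bG_i$ in degree $i$, with tame level $U$ and coefficients in $E$, and let $\wt M$ be the dual of its unit ball. For $i=0$, $\wt H$ consists of the continuous functions on $\bG_0(F)\backslash\bG_0(\A_f)/U$. For $i=1$, $\wt M$ is the inverse limit of the Tate modules of the Jacobians in the tower, tensored with $\cl O$.

By \cite{Em}, $\wt H$ is admissible, and its locally algebraic vectors are, over $\bar\Q_\ell$,
\begin{equation}\label{alg}
\bigoplus_\pi\bigl(\pi_w\otimes W_{k(\pi)}\otimes(\pi_f^w)^U\bigr)^{\oplus2^i},
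\end{equation}
together with a non-cuspidal part. That part has density zero and will be ignored. Let $\T\subset\End_G(\wt M)$ be the closed $\cl O$-algebra generated by the $T(\fr q)$ with $\fr q\nmid\fr{Nd}\ell$.

\begin{lemma}\label{lg}
The ring $Z$ of {\rm(P1)} acts through $\T$, and it acts on the Hecke eigenspace of $\pi$ through the trace of $\rho_\pi$ at $w$. The ring $\T$ is noetherian and semi-local. Finitely many of the $a_{\fr q}$ separate the forms in \eqref{alg}.
\end{lemma}

\begin{proof}
We first check that $\wt M$ is torsion-free over $\Lambda_m:=\cl O[\![G_m]\!]$ for large $m$. For $i=0$ it is free. For $i=1$ it is the middle homology of a complex $C_2\to C_1\to C_0$ of finite free modules, where we may take $C_2=0$ in the case of modular curves. In the compact case, Poincar\'e duality identifies the cokernel of the transpose of $C_2\to C_1$ with the completed homology $N$ in degree $0$, which is finite over $\cl O$. So the torsion submodule $\Ext^1(N,\Lambda_m)$ of $\mathrm{coker}(C_2\to C_1)$ is zero.

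Let $g$ lie in the decomposition group at $w$. By the \v Cebotarev theorem and the compactness of $\T$, some $t(g)\in\T$ has eigenvalue $\mathrm{tr}\,\rho_\pi(g)$ on every $\pi$. Let $t'(g)\in Z$ be the universal trace. By (P3) and local-global compatibility (\cite{Sa2}), $t(g)-t'(g)$ kills the $\pi$-part of \eqref{alg} whenever $\pi_w$ is unramified and $\rho_\pi$ is irreducible at $w$. The other forms unramified at $w$ are ordinary at $w$, so their number is bounded in each weight by Hida theory. By Lemma \ref{growth}, the cokernel of $t(g)-t'(g)$ on $\wt M$ has full rank. The image is therefore torsion, hence zero.

The $t'(g)$ generate $Z$ topologically, which proves the first assertion. By (P1), $\T$ is finite over $Z$. It is thus noetherian and semi-local, and topologically generated by finitely many $T(\fr q)$.
\end{proof}

Let $H\subset\wt H$ be the closed subspace on which the trace maps to lower levels at $\fr N$ vanish, the Atkin--Lehner involutions have the signs corresponding to $\Delta$, and $\PGL_2(\cl O_{F,\fr q})$ acts by its non-trivial quadratic character for $\fr q\mid\fr d$. The part of \eqref{alg} lying in $H$ is the sum of $(\pi_w\otimes W_{k(\pi)})^{\oplus2^i}$ over $\pi\in\cl A(\Delta,w)$.

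Let $M$ be the corresponding quotient of $\wt M$. For $s=\pm1$ let $M_T^s$ be the $s$-eigenspace of $j$ on the coinvariants $M_T$. It is a finite $\T$-module, by (P1), Lemmas \ref{modl} and \ref{lg}, and the topological Nakayama lemma. Its fibre $M_T^s(\pi)$ at a form $\pi$ is dual to $H[\pi]^{T,s}$, where $H[\pi]$ is the Hecke eigenspace.

\subsection{Components}

We identify a subset of $\Spec\T[1/\ell]$ with the set of forms of $\cl A(\Delta,w)$ lying in it.

\begin{prop}\label{comp}
There are finitely many disjoint irreducible locally closed subsets $\cl C$ of $\Spec\T[1/\ell]$, called the \emph{components} for $B_i$, with the following properties.
\begin{enumerate}
\item Each $\cl C$ has positive density. Its proper closed subsets are thin, and so is the complement of the union of all the $\cl C$.
\item For every non-split torus $T$ and sign $s$, the restriction of $M_T^s$ to the reduced scheme $\cl C$ is locally free of rank $2^i$.
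\item If $\pi\in\cl C$ is $T$-distinguished, then all vectors in $H[\pi]^{T,s(\pi)}$ are locally algebraic.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{growth} to the subspace of $H$ killed by an ideal of $\T$. It shows that every closed set, hence every constructible set, has a density, and that these densities lie in a fixed discrete subgroup of $\Q$. Choose a family of disjoint locally closed sets of positive density with as many members as possible. Replace each member by a minimal relatively closed subset of positive density. These subsets are irreducible and satisfy (1).

Property (1) persists if we remove proper closed subsets. There are three conjugacy classes of $T$, so we may assume that all the $M_T^s$ are locally free on $\cl C$. The locus where the pseudocharacter at $w$ is reducible is closed. It has density zero, because it contains boundedly many forms unramified at $w$ in each weight. We remove it too.

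For $\pi\in\cl C$, Lemma \ref{lg} and (P2) give $H[\pi]\simeq\Pi(V)^n$. Comparing locally algebraic vectors gives $n\leq2^i$. By Proposition \ref{two}, the ranks of $M_T^+$ and $M_T^-$ on $\cl C$ add up to at most $2^{i+1}$. On the other hand, $\cl C$ contains forms unramified at $w$ in every large weight. These are distinguished, and $s(\pi)$ takes both values on them. So each rank is at least $2^i$. This proves (2), and (3) follows by comparing dimensions.
\end{proof}

\section{Central values: the definite case}

In this section $i=0$. For a component $\cl C$, let $\cl C^+$ be the set of $\pi\in\cl C$ with $\eps(\pi)=1$ and even conductor exponent at $w$.

\subsection{A dichotomy}

Let $K$ be adapted to $(B_0,T)$, let $\eta$ be allowed, and let $g\in\bG_0(\A_f^w)$. For $\phi\in H^T$ the function $t\mapsto\eta(N_{K/F}t)\phi(tg)$ factors through a fixed finite quotient of $\bS(F)\backslash\bS(\A_f)$. Let $\cl J_{g,\eta}(\phi)$ be its average. This is a continuous functional, so it defines an element of $M_T^s[1/\ell]$ for each sign $s$. On locally algebraic vectors it is the classical period of (W3).

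\begin{prop}\label{dich}
Let $\cl C$ be a component and $\eta$ an allowed character. The set of $\pi\in\cl C^+$ with $L(\pi\otimes\eta,\half)=0$ is either thin or equal to $\cl C^+$.
\end{prop}

\begin{proof}
Take $T$ unramified. By (W1) and (W2), all $\pi\in\cl C^+$ are distinguished and have the same sign $s=s(\pi)$. Suppose that $L(\pi_1\otimes\eta,\half)\neq0$ for some $\pi_1\in\cl C^+$. By (W5) and (W3) there are $K$ and $g$ such that $\cl J_{g,\eta}$ is non-zero in $M_T^s(\pi_1)$. As a section of a line bundle on $\cl C$, it then vanishes only on a thin set. For $\pi\in\cl C^+$ outside this set it is non-zero on a locally algebraic vector, by Proposition \ref{comp}(3). Hence $L(\pi\otimes\eta,\half)\neq0$ by (W3).
\end{proof}

\subsection{Simultaneous vanishing of twists}

Fix $\Delta$ with $\fr d=1$ and $v\nmid\fr N$. For large $Q$, let $\cl A_Q$ be the set of $\pi\in\cl A(\Delta)$ with $\eps(\pi)=1$ and $Q\leq k(\pi)\leq2Q$. For a function $\Psi$ on $\cl A_Q$ put $\|\Psi\|^2:=Q^{-2}\sum_\pi|\Psi(\pi)|^2$.

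\begin{lemma}\label{sieve}
Let $|c_{\fr n}|\leq1$, where $\fr n$ runs over the ideals prime to $\fr N$ with $Y<N\fr n\leq2Y$. For every $\epsilon>0$,
\[ \Bigl\|\sum c_{\fr n}\lambda_\pi(\fr n)N\fr n^{-1/2}\Bigr\|^2\ll_\epsilon Y^\epsilon\Bigl(Y^{-1}\sum|c_{\fr n}|^2+Y^2Q^{-3}\Bigr). \]
\end{lemma}

\begin{proof}
On $\bG_0(F_\sigma)=\mathrm{SO}(3)$, let $f$ be the convolution square of the normalized indicator function of the rotations of angle at most $1/(10Q)$. Then $0\leq f\ll Q^3$. It acts by a non-negative scalar on every irreducible representation, and by a scalar $\geq\half$ on those of dimension at most $2Q$.

Consider the automorphic forms on $\bG_0$ of level $U$ which are invariant at the other real places. The trace of $T(\fr r)f$ on this space is $\ll Q^3\nu(\fr r)$. Here $\nu(\fr r)$ counts the $\gamma\in\bG_0(F)$ which occur in the correspondence $T(\fr r)$, for one of finitely many Eichler orders, and have angle at most $1/Q$ at $\sigma$. Each $\pi\in\cl A_Q$ contributes a subspace of dimension $\gg Q$. Positivity and the Hecke relations therefore bound the left side of the lemma by a constant times
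\[ Y^{-2}\sum_{\fr n,\fr n'}|c_{\fr n}c_{\fr n'}|\sum_{\fr e\mid(\fr n,\fr n')}N\fr e\cdot\nu(\fr n\fr n'\fr e^{-2}). \]
The identity contributes $O(1)$ to $\nu$. By the Cauchy--Schwarz inequality its total contribution is $\ll Y^{\epsilon-1}\sum|c_{\fr n}|^2$.

Now count the pairs $(\gamma,\fr r)$ with $\gamma\neq1$ and $N\fr r\leq R^2$. Up to bounded ambiguity, such a pair is given by an element $x$ of a fixed lattice in $B_0$. Multiplying by a unit, we may assume that $x$ has size $O(R^{1/d})$ at every real place. There are $O(R)$ choices for its trace. Its trace zero part is non-zero and has size $O(R^{1/d}/Q)$ at $\sigma$. A box in $F\otimes\mathbb R$ centred at $0$, with sides parallel to the axes and volume $V$, contains $O(V)$ non-zero elements of a given fractional ideal. So there are $O(R^3/Q^3)$ choices for the trace zero part. These pairs contribute
\[ \ll Y^{\epsilon-2}\sum_{\fr e}N\fr e\,(Y/N\fr e)^4Q^{-3}\ll Y^{2+\epsilon}Q^{-3}.\qedhere \]
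\end{proof}

Let $z$ be a large parameter, fixed before $Q$. Let $\fr m$ be $4$ times the product of the primes which have norm at most $z$ or divide $6\,\mathrm{disc}(F)\fr Nv$. Put $X:=Q^{1/10}$. Let $\cl B$ be the set of $a\in\cl O_F$ with $a\equiv1\pmod{\fr m}$ and all conjugates in $[X^{1/d},2X^{1/d}]$. Let $\cl B^*$ be the subset where $(a)$ is a product of distinct good primes.

The series $\sum_{\fr q}N\fr q^{-2}$ and $\sum_{\deg\fr q\geq2}N\fr q^{-1}$ converge, and $O(X/N\fr b)$ elements of $\cl B$ are divisible by any given $\fr b$. Hence $|\cl B^*|\geq|\cl B|/2$ if first $z$ and then $Q$ is large. For $a\in\cl B^*$, the character $\chi_a$ of $F(\sqrt a)/F$ has conductor $(a)$ and is locally trivial at the real places and at the primes dividing $\fr m$.

In the rest of this subsection, $\fr n$ runs over ideals prime to $\fr m$, and $\theta:=1/(4d)$.

\begin{lemma}\label{chars}
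Let $c>0$ and $\cl D\subset\cl B^*$ with $|\cl D|\geq c|\cl B|$. Put $b(\fr n):=|\cl D|^{-1}\sum_{a\in\cl D}\xi_a\chi_a(\fr n)$, where $|\xi_a|\leq1$. There is $\theta'>0$, depending only on $F$, such that for large $Q$
\[ \sum_{N\fr n\leq Y}|b(\fr n)|^2\ll_cY^{1/2}\quad(Y\leq X^\theta),\qquad
\sum_{N\fr n\leq Y}|b(\fr n)|^2\ll_{c,z}YX^{-\theta'}\quad(X^\theta\leq Y\leq X^{13}). \]
\end{lemma}

\begin{proof}
Consider the functions $a\mapsto(\frac a{\fr n})$ on $\cl B$, for square-free $\fr n$ of norm at most $X^\theta$. Counting lattice points in residue classes shows that the normalized inner product of two distinct ones is $O_z(X^{2\theta-1/d})$. Their Gram matrix thus has norm at most $2$ for large $Q$. Bessel's inequality gives $\sum_{\fr n}|b(\fr n\fr r^2)|^2\leq2/c$ for each $\fr r$, the sum being over these $\fr n$. Summing over $\fr r$ proves the first bound.

For given $a$, the character $\chi_a\chi_{a'}$ is non-trivial for all but $O(1)$ values of $a'$. Its sum over $N\fr n\leq Y'$ is then $O(X^AY'^{1-\delta})$ for some $A,\delta>0$, by Landau's estimate. Expanding the square, we find a constant $C$ such that, for all coefficients $\xi_a$,
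\begin{equation}\label{long}
\sum_{N\fr n\leq Y'}|b(\fr n)|^2\ll Y'/X\qquad(Y'\geq X^C).
\end{equation}
Fix an integer $h\geq C/\theta$. Choose $|\zeta_{\fr n}|=1$ with $\zeta_{\fr n}b(\fr n)=|b(\fr n)|$, and put $P(a):=\sum_{N\fr n\leq Y}\zeta_{\fr n}\chi_a(\fr n)$. By H\"older's inequality,
\[ \Bigl(\sum_{N\fr n\leq Y}|b(\fr n)|\Bigr)^h\leq|\cl D|^{-1}\sum_a\xi'_aP(a)^h \]
for suitable $|\xi'_a|=1$. Now $P(a)^h$ is a sum of length $Y^h$ with coefficients $O(X^\epsilon)$. By Cauchy--Schwarz and \eqref{long}, the right side is $\ll Y^hX^{-1/3}$. As $|b(\fr n)|\leq1$, we may take $\theta'=1/(3h)$.
\end{proof}

\begin{prop}\label{simult}
Let $c>0$. If $z$ is large in terms of $c$, and $Q$ is large in terms of $z$, the following holds. Whenever $\cl F\subset\cl A_Q$ and $\cl D\subset\cl B^*$ satisfy $|\cl F|\geq cQ^2$ and $|\cl D|\geq c|\cl B|$, there are $\pi\in\cl F$ and $a\in\cl D$ with $L(\pi\otimes\chi_a,\half)\neq0$.
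\end{prop}

\begin{proof}
Suppose that all these values vanish. The root numbers are $+1$, and the Euler factors at $\fr m$ do not depend on $a$. Integrating the completed $L$-function at $\half+s$ against $e^{s^2}ds/s$ gives
\[ 0=\sum_{\fr n}\frac{\lambda_\pi(\fr n)\chi_a(\fr n)}{N\fr n^{1/2}}V_\pi\Bigl(\frac{N\fr n}{Na}\Bigr),\qquad V_\pi(y)=\frac1{2\pi i}\int_{(2)}\gamma_\pi(s)y^{-s}\frac{ds}s. \]
Here $\gamma_\pi$ collects $e^{s^2}$, the gamma factors, the fixed part of the conductor and the Euler factors at $\fr m$, normalized so that $\gamma_\pi(0)=1$. By the Ramanujan bound and Stirling's formula, $\gamma_\pi$ is holomorphic for $\Re s\geq-\frac14$, and $\gamma_\pi(s)\ll_{z,\Re s}Q^{\Re s}e^{-(\Im s)^2}$.

Hence $V_\pi(y)=1+O_z((y/Q)^{1/4})$, and the terms with $N\fr n>Q^{5/4}$ are negligible. Average over $a\in\cl D$. For $\pi\in\cl F$ we get
\[ 0=1+\Psi_1(\pi)+\Psi_2(\pi)+o(1),\qquad\Psi_1(\pi):=\sum_{z<N\fr n\leq X^\theta}\frac{\lambda_\pi(\fr n)b(\fr n)}{N\fr n^{1/2}}, \]
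where $b$ is formed with $\xi_a=1$ and $\Psi_2$ is the contribution of $X^\theta<N\fr n\leq Q^{5/4}$.

Split $\Psi_1$ into dyadic ranges. Lemmas \ref{sieve} and \ref{chars} give $\|\Psi_1\|\leq O_c(z^{-1/5})+o(1)$. In $\Psi_2$, move the contour to $\Re s=1/\log Q$ and apply the same lemmas under the integral, with $\xi_a$ proportional to $Na^s$. This gives $\|\Psi_2\|\ll Q^\epsilon(X^{-\theta'/2}+Q^{-1/4})=o(1)$. Therefore $c^{1/2}\leq O_c(z^{-1/5})+o(1)$, which is false for large $z$ and $Q$.
\end{proof}

\subsection{Non-vanishing on components}

\begin{teo}\label{rank0}
Let $\Delta$ be a tame datum with $\fr d=1$ and $v\nmid\fr N$. The set of $\pi\in\cl A(\Delta,v)$ with even conductor exponent at $v$, $\eps(\pi)=1$ and $L(\pi,\half)=0$ is thin.
\end{teo}

\begin{proof}
Call a tame datum $\Delta'$ \emph{regular} if the number of $\pi\in\cl A(\Delta')$ of weight $k$ with $\eps(\pi)=1$ and $L(\pi,\half)=0$ is bounded in $k$. Let $w$ be a good prime not occurring in $\Delta'$, and let $\Delta'w$ be obtained by multiplying the ideal $\fr d$ of $\Delta'$ by $w$. We claim that the following are equivalent:
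\begin{itemize}
\item[(a)] $\Delta'$ is regular;
\item[(b)] for every component $\cl C$ of $\cl A(\Delta',w)$, the vanishing set of $L(\pi,\half)$ in $\cl C^+$ is thin;
\item[(c)] $\Delta'w$ is regular.
\end{itemize}
Indeed, $\cl A(\Delta')$ and $\cl A(\Delta'w)$ consist of the $\pi\in\cl A(\Delta',w)$ containing, respectively, the trivial and the non-trivial quadratic character $\tau$ of $G_0$. All these forms have even conductor exponent at $w$. So (b) implies (a) and (c), by \eqref{density}. Conversely, each $\cl C$ contains $\gg k$ forms of either type in every large weight $k$, and their root number is $+1$ for $k$ in one class modulo $4$. So either (a) or (c) gives a non-zero value in $\cl C^+$, and (b) follows from Proposition \ref{dich}.

It remains to show that $\Delta$ is regular. Suppose it is not. By induction on the number of primes, the datum with $\fr d=(a)$ is not regular for any $a\in\cl B^*$. Its forms are the $\pi\otimes\chi_a$ with $\pi\in\cl A(\Delta)$. Apply Proposition \ref{dich} at $v$, with $\eta=\chi_a$. It gives a component $\cl C_a$ of $\cl A(\Delta,v)$ such that $L(\pi\otimes\chi_a,\half)=0$ for \emph{all} $\pi\in\cl C_a^+$.

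The components of $\cl A(\Delta,v)$ do not depend on $z$ or $Q$. Let $h$ be their number. One of them, $\cl C$, equals $\cl C_a$ for at least $|\cl B|/(2h)$ values of $a$. Moreover $|\cl C^+\cap\cl A_Q|\gg Q^2$. This contradicts Proposition \ref{simult}.
\end{proof}

Theorem \ref{D} follows by taking $\tau$ trivial and summing over the possible signs.

\section{Central derivatives: the indefinite case}

From now on $w=v$ and $\fr d=1$.

\subsection{Logarithms of Heegner points}

Fix a non-split torus $T$. Let $B_2$ be obtained from $B_0$ by switching the invariants at $\sigma$ and $v$. Let $\cl Y$ be the tower of Shimura curves for $\bG_2:=B_2^\times/F^\times$. The \v Cerednik--Drinfeld theorem (\cite{BZ}; see also \cite[\S6]{Sc}) gives a Hecke equivariant uniformization, rigid analytic at each finite level:
\[ \cl Y(\C_p)=\bG_0(F)\backslash\bigl(\Sigma\times\bG_0(\A_f^v)\bigr). \]
Here $\Sigma$ is the limit of Drinfeld's finite \'etale coverings of the $p$-adic upper half plane $\Omega$. It is a torsor under $\bG_2(F_v)$ with a commuting continuous action of $G$.

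Let $z_0,\bar z_0\in\Omega$ be the fixed points of $T$, and choose $\tilde z\in\Sigma$ above $z_0$. Then $t\tilde z=\tilde z\,\iota(t)$ for an embedding $\iota:T\to\bG_2(F_v)$. If $K$ is adapted to $(B_0,T)$, the point $y=[\tilde z,1]$ is fixed by $\bS(F)$, embedded at $v$ through $\iota$. It is thus a CM point as in (W4), and $yt=[t_v\tilde z,t^v]$ for $t\in\bS(\A_f)$.

Let $\pi\in\cl A(\Delta,v)$ have weight two and not be $T$-distinguished. By (W1), the $\pi$-part of the holomorphic differentials on $\cl Y$ contains a non-zero element $\omega$ fixed by $U$ and $\iota(T)$. Let $\log_\omega$ be the corresponding $p$-adic logarithm on the Jacobian at a suitable finite level. Define
\[ \Phi(x):=\log_\omega(e\cdot x)\quad\bigl(x\in\cl Y(\C_p)\bigr),\qquad\phi_\pi(h):=\Phi\bigl([h_v\tilde z,h^v]\bigr)\quad\bigl(h\in\bG_0(\A_f)\bigr). \]

\begin{lemma}\label{log}
For $i=0$, the function $\phi_\pi$ lies in $H[\pi]^T\otimes\C_p$. Its projections to both eigenspaces of $j$ are non-zero.
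\end{lemma}

\begin{proof}
The function $\Phi$ is locally analytic and $\iota(T)$-invariant. So $\phi_\pi$ is continuous, left invariant under $\bG_0(F)$ and right invariant under $TU$. The map $\omega\mapsto\phi_\pi$ commutes with all Hecke correspondences away from $v$, including those used to define $H$. This proves the first assertion.

The differential $d\Phi$ is a non-zero multiple of $\omega$, and $\bG_0(\A_f^v)$ is transitive on the geometric components at each level. We may therefore choose $h^v$ such that $\Phi$ is not constant near $[\tilde z,h^v]$. The coverings of $\Omega$ are \'etale and $j\tilde z$ lies above $\bar z_0$. So for $g\in G$ close to $1$,
\[ \phi_\pi(g,h^v)=f_1(gz_0),\qquad\phi_\pi(gj,h^v)=f_2(g\bar z_0), \]
where $f_1$ and $f_2$ are convergent power series and $f_1$ is not constant. The points $x=gz_0$ fill an open subset of the splitting field of $T$, and $g\bar z_0=\bar x$. As $x$ and $\bar x$ are independent $\Q_p$-analytic coordinates, an identity $f_1(x)=\pm f_2(\bar x)$ is impossible. Hence $j\phi_\pi\neq\pm\phi_\pi$.
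\end{proof}

\begin{prop}\label{nondist}
The set of $\pi\in\cl A(\Delta,v)$ of weight two which are not $T$-distinguished and have $r(\pi)\geq2$ is thin.
\end{prop}

\begin{proof}
Let $\cl C$ be a component for $B_0$. By Theorem \ref{rank0} it contains a form $\pi_1$, unramified at $v$ and of large weight, with $L(\pi_1,\half)\neq0$. This form is $T$-distinguished; put $s:=s(\pi_1)$. By (W5) and (W3) there are $K$ and $g$ such that $\cl J_g:=\cl J_{g,1}$ is non-zero in $M_T^s(\pi_1)$. By Proposition \ref{comp}, $\cl J_g$ is non-zero on the \emph{line} $H[\pi]^{T,s}$ for all $\pi\in\cl C$ outside a thin set.

Let such a $\pi$ have weight two and not be distinguished. By Lemma \ref{log}, the vector $\phi_\pi+s\,j\phi_\pi$ spans that line. So $\cl J_g(\phi_\pi)$ or $\cl J_g(j\phi_\pi)$ is non-zero. Take for $j$ the $v$-component of an element $J\in\bG_0(F)$ which acts on $\bS$ by inversion. Left invariance gives $\cl J_g(j\phi_\pi)=\cl J_{g'}(\phi_\pi)$ with $g'=(J^v)^{-1}g$. We may thus assume that $\cl J_g(\phi_\pi)\neq0$.

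By construction, $\cl J_g(\phi_\pi)$ is a non-zero multiple of $\log_\omega(e\sum_tytg)$. This Heegner divisor therefore has non-zero $\pi$-component. By (W4), $L'(\pi_K,\half)\neq0$, so $r(\pi)\leq1$.
\end{proof}

\subsection{Big Heegner classes}

Now let $i=1$ and let $T$ be unramified. Take $K$ adapted to $(B_1,T)$, a CM point $y$ as in (W4), and $g\in\bG_1(\A_f^v)$. Put
\[ \cl Z:=\bS(F)\backslash\bS(\A_f)/\bigl(\bS(\A_f^v)\cap gUg^{-1}\bigr). \]
The torus $T$ acts on $\cl Z$ with finitely many orbits and finite stabilizers. The group $G_K:=\mathrm{Gal}(\bar K/K)$ acts by Shimura's reciprocity law. We may assume that $T\subset G_0$.

Let $J_m$ be the Jacobian of level $UG_m$, and put $\cl Z_m:=\cl Z/(T\cap G_m)$. The map $t\mapsto e\cdot(ytg)$ defines a $1$-motive $\Z[\cl Z_m]\to J_m$. The inverse limit of the Tate modules of these $1$-motives is an extension
\[ 0\longrightarrow\wt M\longrightarrow\cl E\longrightarrow\cl O[\![\cl Z]\!]\longrightarrow0 \]
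of $T\times G_K$-modules. The stabilizers being finite, $H_1(T,\cl O[\![\cl Z]\!])[1/p]=0$. So the sequence remains exact after taking $T$-coinvariants and inverting $p$. The sum of the $T$-orbits in $\cl Z$ is $G_K$-invariant. Its coboundary gives, for each sign $s$, a class
\[ \kappa^s\in H^1\bigl(K,M_T^s[1/p]\bigr). \]

Let $\cl C$ be a component for $B_1$, and let $\pi\in\cl C$ be distinguished of weight two, with $s(\pi)=s$. By Proposition \ref{comp}(3), $M_T^s(\pi)$ is the $\pi$-part of $(V_pJ_m)_T$ for large $m$. The specialization $\kappa^s(\pi)$ is a non-zero multiple of the $\pi$-part of the Kummer class of $e\sum_tytg$. The Kummer map is injective on $J_m(K)\otimes\bar\Q_p$. Hence $\kappa^s(\pi)\neq0$ exactly when this Heegner divisor has non-zero $\pi$-component.

\begin{prop}\label{dist}
The set of $\pi\in\cl A(\Delta,v)$ of weight two with even conductor exponent at $v$, $\eps(\pi)=-1$ and $r(\pi)\geq2$ is thin.
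\end{prop}

\begin{proof}
Fix a component $\cl C$ for $B_1$. A supercuspidal representation of $G$ with conductor exponent $2m$ is compactly induced from a representation $\tau$ of $G_0/G_m$ of dimension $(p-1)p^{m-1}$, and no other irreducible representation contains $\tau$. For each value of the local root number there are $\gg p^m$ such $\tau$. By \eqref{density}, the weight two forms in $\cl C$ of this kind with $\eps(\pi)=-1$ do not form a thin set. They are not distinguished by a ramified torus. Proposition \ref{nondist}, applied to that torus, shows that one of them, $\pi_1$, has $r(\pi_1)=1$.

The form $\pi_1$ is distinguished by our unramified torus $T$. Put $s:=s(\pi_1)$. By (W5) and (W4) we can choose $K$ and $g$ with $\kappa^s(\pi_1)\neq0$. Represent $\kappa^s$ by a cocycle $\kappa$, with values in the sections of the rank two bundle $M_T^s$ on $\cl C$. Choose a Frobenius element $\gamma\in G_K$ such that $\gamma-1$ is invertible at $\pi_1$. For $h\in G_K$, consider the section
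\[ \det(\gamma-1)\,\kappa(h)-(h-1)\,\mathrm{adj}(\gamma-1)\,\kappa(\gamma). \]
It vanishes at every point where $\kappa$ becomes a coboundary, and for some $h$ it is non-zero at $\pi_1$. Therefore $\kappa^s(\pi)\neq0$ outside a thin subset of $\cl C$.

If $\pi$ has weight two, even conductor exponent and $\eps(\pi)=-1$, then it is distinguished and $s(\pi)=s$ by (W2). So $\kappa^s(\pi)\neq0$ implies $L'(\pi_K,\half)\neq0$, and hence $r(\pi)=1$.
\end{proof}

\subsection{Analytic ranks in the tower}

\begin{proof}[Proof of Theorem \ref{B}]
There are finitely many tame data with the given $\fr N$ and $\fr d=1$; fix one. Let $\cl S$ be the set of weight two forms in $\cl A(\Delta,v)$ with $r(\pi)\geq2$. Those of odd conductor exponent form a thin set, by Proposition \ref{nondist} for the unramified torus. Those of even exponent form a thin set, by Theorem \ref{rank0} and Proposition \ref{dist}. Hence
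\[ \sum_{\pi\in\cl S}\dim\pi_v^{G_m}=O(p^{2m}). \]
Suppose that $\pi_v$ has conductor exponent $n$, with $2\leq n\leq2m$. Its new vector in the Kirillov model is the indicator function of $\Z_p^\times$. The translate supported on $p^{-m}\Z_p^\times$ is fixed by $G_m$. So are the translates of the latter by the upper unipotent matrices in $G_0$, and they span a space of dimension $(p-1)p^{m-1}$. Thus $\cl S$ contains $O(p^m)$ forms of conductor exponent at most $2m$.
\end{proof}

\section{Hecke fields in Hida families}\label{sec-fields}

Put $\Gamma:=1+p\Z_p$, and write $[\beta]$ for the group-like element of $\beta\in\Gamma$. Let $\I\supset\Z_p[\![\Gamma]\!]$ be a domain finite over $\Z_p[\![\Gamma]\!]$. A point $x:\I\to\bar\Q_p$ has \emph{type} $(n,\psi)$ if $x([\beta])=\beta^n\psi(\beta)$, where $n\geq0$ and $\psi$ has finite order.

\begin{defi}
A \emph{$v$-adic family} consists of $\I$, an ideal $\fr N$ prime to $v$, and elements $a_{\fr q}\in\I$ for $\fr q\nmid\fr Np$, with the following property. For each $x$ of type $(n,\psi)$ there is a form $\pi_x$ of weight $2n+2$, with conductor dividing $\fr Nv^\infty$ and $a_{\fr q}(\pi_x)=x(a_{\fr q})$, such that $\pi_{x,v}$ is a subquotient of a principal series $\mathrm{Ind}(\xi,\xi^{-1})$ with $\xi|_\Gamma=\psi$.
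\end{defi}

By Hida's control theorem (\cite{Hi1}), the curves in Theorem \ref{A} are $v$-adic families. Put $\cl K:=\Q(\mu_{p^\infty})$. Let $\I'$ be one of the finitely many irreducible components of $\I\otimes\bar\Q_p$. It contains the group ring $\bar\Q_p[\Gamma]$ and has points of every type.

\subsection{Algebraicity over the group ring}

\begin{lemma}\label{integral}
Let $a\in\I'$ and $n\geq0$. Suppose that, for infinitely many $x$ of type $(n,\cdot)$, the values $x(a)$ are algebraic integers with uniformly bounded complex conjugates and bounded degree over $\cl K$. Then $a$ is integral over the ring $\Z\bigl[\beta^{-n}[\beta]:\beta\in\Gamma\bigr]$.
\end{lemma}

\begin{proof}
Write an integer of $\Q(\mu_{p^m})$ as $\sum_{i<p^{m-1}}b_i\zeta^i$, with $b_i\in\Z[\mu_p]$ and $\zeta$ primitive. The mean of its squared absolute value, over the embeddings extending a given embedding of $\Q(\mu_p)$, is $\sum|b_i|^2$. So an integer of $\cl K$ with bounded conjugates is a sum of boundedly many elements of $\pm\mu_{p^\infty}$. Apply this to the coefficients of the minimal polynomials of the $x(a)$ over $\cl K$. We get one polynomial $P\in\Z[Y_1,\dots,Y_r][X]$, monic in $X$, such that $P(x(a),\zeta_x)=0$ for infinitely many $x$ and suitable $\zeta_x\in\mu_{p^\infty}^r$.

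Put $t:=(1+p)^{-n}[1+p]$, and let $R(t,Y)$ be the norm of $P(a,Y)$ down to $(\Z_p[\![\Gamma]\!]\otimes\bar\Q_p)[Y]$. This is a bounded function on a formal torus, and it vanishes at the torsion points $(x(t),\zeta_x)$. By Monsky's theorem (\cite{Mon}; see also \cite{Se}), the torsion zeros of such a function lie on finitely many torsion translates of formal subtori on which it vanishes identically.

On one of these translates $t$ is not constant. So there are $b\geq0$, $\zeta_i\in\mu_{p^\infty}$ and $s_i\in\Z_p$ such that $R$ vanishes on the curve $t=q^{p^b}$, $Y_i=\zeta_iq^{s_i}$. These $Y_i$ are integral over the ring in the statement, and a conjugate of $a$ is a root of $P(X,Y)$. Hence that conjugate, and therefore $a$, is integral over this ring.
\end{proof}

\subsection{Growth of degrees}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose that $[\cl K\Q(\pi_x):\cl K]$ is bounded for infinitely many $x$ of weight two. We may assume that they lie on $\I'$. Recall that the numbers $a_{\fr q}(\pi)$ are totally real, with all conjugates bounded by $2N\fr q^{1/2}$. In a fixed weight they become integral after multiplication by a fixed power of the residue characteristic $\ell$ of $\fr q$, and in weight two they are integral.

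By Lemma \ref{integral}, $a_{\fr q}$ is integral over $\Z[\Gamma]$. The group $\Gamma$ is torsion-free, so its group ring over an integrally closed domain is integrally closed. The minimal polynomial of $a_{\fr q}$ over the fraction field of $\bar\Q_p[\Gamma]$ therefore has the form
\[ P=\sum_{h,\beta}c(h,\beta)[\beta]X^h, \]
where the $c(h,\beta)$ are algebraic integers. Let $\Xi_{\fr q}\subset\Gamma$ be the finite set of $\beta$ that occur. Put $P_n:=\sum c(h,\beta)\beta^n[\beta]X^h$. It is monic and irreducible, and $x(a_{\fr q})$ is a root of $\psi(P_n)$ when $x$ has type $(n,\psi)$. A non-zero element of $\bar\Q_p[\Gamma]$ is killed by only finitely many $\psi$. Taking resultants gives:
\begin{itemize}
\item[($*$)] if two monic irreducible polynomials over $\bar\Q_p[\Gamma]$ acquire a common root under infinitely many $\psi$, they are equal.
\end{itemize}
We now study the elements $\beta\in\Xi_{\fr q}$ as $p$-adic numbers.

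\emph{Step 1: $\beta$ is algebraic.} Let an automorphism of $\bar\Q_p$ over $\bar\Q$ act on the coefficients of $P_1$. It fixes every $x(a_{\fr q})$, so it fixes $P_1$ by ($*$). Hence it fixes $\beta$.

\emph{Step 2: every complex conjugation $\alpha$ of $\bar\Q$ sends $\beta$ to $\beta^{-1}$.} The $x(a_{\fr q})$ are totally real. By ($*$), $P_n$ is unchanged if we apply $\alpha$ to the coefficients and replace $[\beta]$ by $[\beta^{-1}]$. Thus $\alpha(c(h,\beta))\alpha(\beta)^n=c(h,\beta^{-1})\beta^{-n}$. Now compare $n=0$ and $n=1$.

\emph{Step 3: $\beta$ is a unit away from $\ell$.} For fixed $n$, the roots of the $\psi(P_n)$ have bounded degree over $\cl K$, by Step 1. Apply Lemma \ref{integral} to $a_{\fr q}$ times a power of $\ell$. As above, the coefficients $c(h,\beta)\beta^n$ are integral over $\Z[1/\ell]$. This holds for all $n$, so $\beta$ is integral over $\Z[1/\ell]$. So is $\beta^{-1}$, by Step 2.

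\emph{Step 4: one number field contains all the sets $\Xi_{\fr q}$.} By Lemma \ref{lg}, finitely many primes $\fr q_i$ separate the forms of conductor dividing $\fr Nv^\infty$. An automorphism of $\C$ fixing $\sigma(F)$ permutes these forms. If it also fixes the $x(a_{\fr q_i})$, it fixes $\pi_x$. By Step 1 for the $\fr q_i$, there is therefore a constant $D$ with $[\cl K\Q(\pi_x):\cl K]\leq D$ for all $x$ of type $(0,\cdot)$ or $(1,\cdot)$.

Let $n\in\{0,1\}$. The polynomial $P_n$ has finitely many conjugates over $\cl K$. By ($*$), its coefficients lie in $\cl K(x(a_{\fr q}))$ for all but finitely many $x$ of type $(n,\cdot)$. So the coefficients of the $P_n$, for any finite set of primes $\fr q$, generate an extension of $\cl K$ of degree at most $D$. It follows that all the $\Xi_{\fr q}$ lie in one finite extension $\cl K'$ of $\cl K$. They also lie in $\Q_p$, which is linearly disjoint from $\cl K$ over $\Q$. Hence $\cl K'\cap\Q_p$ is the required number field.

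\emph{Step 5: conclusion.} Let $L$ be a Galois number field containing $F$ and all the $\Xi_{\fr q}$. Let $\ell$ be a large prime whose Frobenius elements in $L$ are the complex conjugations, and let $\fr q\mid\ell$. Each prime of $L$ above $\ell$ is fixed by a complex conjugation, so by Step 2 every $\beta\in\Xi_{\fr q}$ is a unit there. By Steps 2 and 3, $\beta$ is an algebraic unit all of whose conjugates have absolute value $1$. It is thus a root of unity in $\Gamma$, that is, $\beta=1$. So $a_{\fr q}$ is constant on $\I'$.

These primes $\ell$ split completely in $F$, so the primes $\fr q$ have positive density. Take points of $\I'$ of weights $2$ and $4$. Their Galois representations have equal traces at these $\fr q$. They have Zariski dense image in $\mathrm{GL}_2$, because they are irreducible, have infinite determinant and contain a non-trivial unipotent element at $u$. By Rajan's theorem \cite[Theorem 2]{Ra} they become isomorphic over a finite extension of $F$. This is impossible, since their Hodge--Tate weights at $v$ differ.
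\end{proof}

\section{Arithmetic applications}\label{sec-appl}

\subsection{Families in one variable}

\begin{teo}\label{onevar}
In a $v$-adic family, $r(\pi_x)\leq1$ for all but finitely many points $x$ of weight two.
\end{teo}

\begin{proof}
Let $x$ have type $(0,\psi)$, with $\psi$ of order $p^{m-1}>1$, and suppose that $r(\pi_x)\geq2$. The form $\pi_x$ has conductor exponent $2m$ at $v$. In weight two the condition $r(\pi)\leq1$ is Galois invariant: for $r=0$ by \cite{Sh}, and for $r=1$ by (W5) and the Gross--Zagier formula (\cite{Zh}, \cite{YZZ}). So all conjugates of $\pi_x$ have analytic rank at least $2$. Theorem \ref{B}, applied to the divisors of $\fr N$, gives $[\Q(\pi_x):\Q]=O(p^m)$.

An automorphism fixing $\pi_x$ preserves $\{\psi,\psi^{-1}\}$. Hence $\Q(\pi_x)$ contains the real subfield of $\Q(\mu_{p^{m-1}})$, whose degree is $\gg p^m$. Thus $[\cl K\Q(\pi_x):\cl K]$ is bounded independently of $x$. By Theorem \ref{C} there are only finitely many such $x$.
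\end{proof}

\subsection{Families in several variables}\label{sec-last}

\begin{proof}[Proof of Theorem \ref{A}]
(1) The domain $\cl R$ is finite and torsion-free over $\Z_p[\![\Gamma\times\Gamma']\!]$, where $\Gamma'\simeq\Z_p^{d-1}$ accounts for the other places above $p$. Let $\psi'$ be a finite order character of $\Gamma'$. By going-down and the control theorem, the irreducible components of the fibre over $\psi'$ are $v$-adic families. These are the curves in the statement, and Theorem \ref{onevar} applies to them. So for every $\psi'$ and all but finitely many $\psi$, every point above $(\psi,\psi')$ has $r(\pi_x)\leq1$. Such pairs $(\psi,\psi')$ are Zariski dense in weight space, so these points are Zariski dense in $\cl X$.

(2) We use the following standard properties (\cite[\S12.7]{Ne}, \cite[\S5]{Di}). On a dense open subset of $\cl X$ the Selmer complex of $\mathbf V$ has locally free cohomology and commutes with specialization. At the classical points of this subset, $\eps(\pi_x)=\eps$ and $\wt H^1_f=H^1_f$. By (1), the subset contains a point of parallel weight two with $r(\pi_x)=(1-\eps)/2$. At that point $\dim H^1_f(F,\rho_{\pi_x})=r(\pi_x)$ by \cite[Theorem A]{Zh}. This determines the rank, and hence the dimension at all classical points of the subset.

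(3) Take $x$ as in (2), so that $L(\pi_x,\half)\neq0$. We may assume that $\pi_x$ is a principal series at all places above $p$. By \cite{FH} there is a CM field $K$ with $L(\pi_{x,K},\half)\neq0$. The $p$-adic $L$-function of \cite[\S1.4]{Di} restricts to a rational function on $\cl X$. It is regular at the non-exceptional classical points $x'$, where its value is a non-zero multiple of $L(\pi_{x',K},\half)$. It is non-zero at $x$, hence on a dense open subset, and there $L(\pi_{x'},\half)\neq0$.
\end{proof}

\end{document}
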